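# Small eigenvalues on hyperelliptic strata: a disproof of Yoccoz's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yoccoz conjectured that Selberg's 1/4 bound holds for the foliated Laplacian on every component of every stratum of abelian differentials and on its congruence covers. We disprove this. On the hyperelliptic components of genus $g$, the first nonzero eigenvalue is $O(g^{-1/2})$, and for large $g$ there are at least $cg^2$ eigenvalues in $(0,1/4)$. At level 2 the conjecture fails for every $g\ge 20000$. The proof uses counts of Delaunay cells to bound the spectral gap from above.

## 1. Introduction

Let $\mathcal M$ be a connected component of a stratum of unit area translation surfaces, with its Masur–Veech probability measure $\mu$. The $\mathrm{SL}_2(\mathbb R)$-orbits foliate $\mathrm{SO}(2)\backslash\mathcal M$ by hyperbolic surfaces. Let $\Delta\ge0$ be the Laplacian along these leaves, in curvature $-1$. Its spectrum in $(0,1/4)$ corresponds to the complementary series in $L^2(\mu)$. Let $\mathcal M(q)$ be the cover defined by the action of the mapping class group on homology modulo $q$.

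**Conjecture** (Yoccoz; see [Ma, Conjecture 1.3]). *For every $\mathcal M$ and every $q\ge2$, the Laplacian of $\mathcal M(q)$, and hence that of $\mathcal M$, has no spectrum in $(0,1/4)$.*

In genus one this is Selberg's eigenvalue conjecture. The best previous results in higher genus are the following.

* Avila, Gouëzel and Yoccoz [AGY] proved that each $\mathcal M$ has a spectral gap.
* Avila and Gouëzel [AG] proved that the spectrum in $[0,1/4-\delta]$ consists of finitely many eigenvalues of finite multiplicity. They asked whether a Masur–Veech measure can have an eigenvalue in $(0,1/4)$.
* Magee [Ma] proved that, for fixed $\mathcal M$, the gap of $\mathcal M(q)$ is uniform over $q$ coprime to a fixed integer. Magee and Rühr [MR] extended this to relative homology.
* Small eigenvalues were known on specially constructed Teichmüller curves [AG, MW].

To my knowledge, the question was undecided for every component of genus at least 2. Magee notes that it was not even known whether $\Delta$ has any nonzero eigenvalue on such a component.

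From now on, $\mathcal M$ is $\mathcal H^{hyp}(2g-2)$ or $\mathcal H^{hyp}(g-1,g-1)$.

**Theorem A.** *There is an absolute constant $C$ such that, whenever $m\ge1$ and $Cm^{1/4}g^{-1/2}<1/4$, the Laplacian of $\mathcal M$ has at least $m$ eigenvalues, counted with multiplicity, in*
$$\big(0,\;Cm^{1/4}g^{-1/2}\big].$$

Eigenfunctions lift to covers, so in large genus the conjecture fails at every level. Moreover, no positive constant can replace $1/4$. At even levels we give explicit constants.

**Theorem B.** *If $g\ge20000$ and $q$ is even, the Laplacian of $\mathcal M(q)$ has an eigenvalue in $(0,35/\sqrt g\,]\subset(0,1/4)$.*

**Corollary C.** *For $g$ sufficiently large, every Teichmüller curve in $\mathcal M$ outside a finite union of proper affine invariant submanifolds has $\lambda_1\le5Cg^{-1/2}$. In particular, its Veech group is not a congruence subgroup of $\mathrm{SL}_2(\mathbb Z)$.*

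We make no claim about small genus or non-hyperelliptic components.

**Method.** Magee and Rühr sort saddle connections by their homology class modulo $q$. They compute mean counts from a Siegel–Veech formula and the symmetry of the congruence cover, and then use the spectral gap to obtain asymptotics. We also compute mean counts, but use them to bound the spectral gap from above.

On a hyperelliptic surface, the class modulo 2 of a saddle connection is a splitting of the regular Weierstrass points into two sets. The classes of the Delaunay edges fit together into a tree. A Siegel–Veech formula for polygons whose sides have prescribed splitting sizes shows that the large-scale shape of this tree changes at rate only $O(g^{-1/2})$ along the Teichmüller flow.

The bottleneck used for Theorem A is modelled on the central triangle argument for the flip walk on triangulations of a convex polygon [MRS, EF]. Describing hyperelliptic surfaces by trees is a known device [DU], as is cutting along homologous saddle connections [EMZ].

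All constants implied by $\ll$ and $\asymp$ are absolute. We leave the zeros unlabelled, since labelling them only passes to a finite cover.

## 2. A spectral criterion

Let $a_t=\mathrm{diag}(e^{t/2},e^{-t/2})$, which moves points a hyperbolic distance $t$. For a real $\mathrm{SO}(2)$-invariant function $f$, put
$$\mathcal E(f)=\tfrac12\|f\circ a_4-f\|^2 .$$
Thus $\mathcal E(1_A)=\mu(A\setminus a_4^{-1}A)$.

The next lemma applies to $\mathcal M$, to its cover with labelled Weierstrass points, and to closed orbits. In each case the measure is ergodic, and the spectrum below $1/4$ is discrete [AG, Theorem 2.3 and Remark 2.4].

**Lemma 1.** *Let $0<\varepsilon<1/4$. Suppose $\mathcal E(f)\le2\varepsilon\|f\|^2$ on a space of $\mathrm{SO}(2)$-invariant functions of dimension $m+1$. Then $\Delta$ has at least $m$ eigenvalues in $(0,\varepsilon]$.*

*Proof.* We have $\langle f\circ a_t,f\rangle=\langle\varphi_\Delta(t)f,f\rangle$, where the spherical function is
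$$\varphi_\lambda(t)=\frac1{2\pi}\int_0^{2\pi}(\cosh t+\sinh t\cos\theta)^{-1/2+u}\,d\theta,\qquad\lambda=\tfrac14-u^2. \tag{1}$$
This function is even in $u$, so it is a power series in $u^2$ with nonnegative coefficients. Hence it is convex in $\lambda\in[0,1/4]$. Also $\varphi_0=1$, and $|\varphi_\lambda|\le\varphi_{1/4}$ for $\lambda\ge1/4$.

Gauss's formula for the arithmetic-geometric mean gives $\varphi_{1/4}(4)=1/\mathrm{AGM}(1,\cosh2)<1/2$. Therefore $1-\varphi_\lambda(4)\ge2\min(\lambda,1/4)$, and
$$\mathcal E(f)\ge2\langle\min(\Delta,1/4)f,f\rangle .$$
So the spectral projection onto $[0,\varepsilon]$ is injective on the given space. Its range is spanned by eigenfunctions, and the eigenvalue $0$ is simple. ∎

## 3. A Siegel–Veech formula for polygons

### 3.1 Tree polygons

For $n\ge3$, let $\mathcal H_n$ be the space of canonical double covers $X$, of any area, of flat spheres in $\mathcal Q(n-4,-1^n)$. Let $\Sigma\subset X$ be the preimage of the distinguished point of order $n-4$. Saddle connections have their endpoints in $\Sigma$.

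The covering involution $\iota$ has derivative $-\mathrm{Id}$. It has $n$ fixed points outside $\Sigma$, which we call *leaves*. The unit area loci of $\mathcal H_{2g+1}$ and $\mathcal H_{2g+2}$ are $\mathcal H^{hyp}(2g-2)$ and $\mathcal H^{hyp}(g-1,g-1)$ [KZ]. The spaces $\mathcal H_3$ and $\mathcal H_4$ consist of tori with one and two marked points.

A saddle connection is parallel to its image under $\iota$, so the two never cross. By adding such pairs, every $\iota$-invariant family of noncrossing saddle connections extends to an $\iota$-invariant triangulation.

In an invariant triangulation, no triangle is preserved by $\iota$, so the leaves are the midpoints of the $n$ invariant edges. Every other edge projects to a separating loop on the sphere. Hence cutting along the invariant edges splits $X$ into two discs $P$ and $-P$. Here $P$ is a *tree polygon*: it consists of $n-2$ Euclidean triangles glued in the pattern of a tree, and has $n$ sides.

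Conversely, let $P$ be any tree polygon with $n$ sides. Gluing each side of $P$ to the corresponding side of $-P$ gives a surface $X(P)\in\mathcal H_n$. Indeed, its quotient is $P$ with every side folded at its midpoint.

Any $n-1$ sides of $P$ form a basis of $H_1(X,\Sigma;\mathbb Z)$. So Lebesgue measure $dX$ in period coordinates is Lebesgue measure on the developed positions of the vertices of $P$, modulo translation. Put
$$V_n=\int_{\mathcal H_n}e^{-\operatorname{area}X}\,dX .$$
Under rescaling to unit area, $V_n^{-1}e^{-\operatorname{area}X}dX$ becomes $\mu$. All probabilities and expectations refer to this measure.

### 3.2 Pieces

For $k\ge2$ and $v\in\mathbb R^2\setminus\{0\}$, let $\mathcal B_k(v)$ be the space of pairs $(Y,e)$, where $Y\in\mathcal H_{k+1}$ and $e$ is an oriented saddle connection with holonomy $v$, preserved by $\iota$ as a set. We call these pairs *pieces*.

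Write $Y=X(P)$ with $e$ a side of $P$. Let $dY$ be Lebesgue measure on the positions of the $k-1$ other vertices of $P$. This is the fibre measure of the period of $e$, so it does not depend on $P$. The *weight* of a set of pieces is its measure under $e^{-\operatorname{area}Y}dY$.

Let $z_k$ be the total weight of $\mathcal B_k(v)$. It is independent of $v$, because $\mathrm{SL}_2(\mathbb R)$ preserves weights and is transitive on nonzero vectors. Let $\mathcal B_1(v)$ consist of one empty piece, with $z_1=1$.

Call a strictly convex polygon $\Pi\subset X$ *admissible* if it is a subpolygon of $P$, made of triangles of $P$, for some presentation $X=X(P)$. Call it *rooted* if a first vertex is chosen. Let $e_1,\dots,e_r$ be its sides in counterclockwise order, with vectors $v_1,\dots,v_r$.

Let $P_i$ be the part of $P$ to the right of $e_i$, and let $k_i+1$ be its number of sides. If $P_i$ is empty, put $k_i=1$. We call $(k_1,\dots,k_r)$ the *sizes* of $\Pi$. They sum to $n$. We obtain pieces
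$$Y_i=(X(P_i),e_i)\in\mathcal B_{k_i}(v_i).$$

**Lemma 2.** *For every measurable $F\ge0$,*
$$\int_{\mathcal H_n}\sum_\Pi F(\Pi,Y_1,\dots,Y_r)\,e^{-\operatorname{area}X}dX=\int e^{-2\operatorname{area}\Pi}\left(\int F\,\prod_ie^{-\operatorname{area}Y_i}dY_i\right)d\Pi .$$
*The sum is over rooted admissible polygons of sizes $(k_1,\dots,k_r)$. The measure $d\Pi$ is Lebesgue measure on rooted convex plane $r$-gons modulo translation. The inner integral is over $\prod_i\mathcal B_{k_i}(v_i)$.*

*Proof.* A nonempty piece $Y_i$ does not depend on the presentation. It is obtained by cutting $X$ along $e_i\cup\iota e_i$, keeping the part that does not contain $\Pi$, and identifying its two boundary sides.

Conversely, given a plane polygon $\Pi$ and arbitrary pieces, cut each $Y_i$ open along $e_i$. Glue its right bank to $\Pi$ and its left bank to $-\Pi$. For an empty piece, glue $\Pi$ directly to $-\Pi$. These two constructions are inverse to each other.

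The vertices of $P$ are those of $\Pi$ together with the $k_i-1$ further vertices of each $P_i$. So the bijection carries $dX$ to $d\Pi\prod dY_i$. Also $\operatorname{area}X=2\operatorname{area}\Pi+\sum\operatorname{area}Y_i$. Almost every $X$ has no nontrivial translation automorphism, so no symmetry factor occurs. ∎

### 3.3 The constants

Let $W_j=\int_0^\pi\sin^j\theta\,d\theta$. Recall that $(j+2)W_{j+2}=(j+1)W_j$ and $W_jW_{j+1}=2\pi/(j+1)$.

We use two results of Athreya, Eskin and Zorich [AEZ, Theorem 1.1 and §4, configurations of type I].

* The volume of $\mathcal Q(n-4,-1^n)$ with labelled poles is $U_n=2\pi^{n-2}W_{n-3}$. In our coordinates, their normalization is $U_n=2(n-1)\,n!\,\mathrm{Leb}\{X\in\mathcal H_n:\operatorname{area}X\le1\}$.
* Let $n\ge5$. On spheres of area $A$, the mean number of saddle connections of length at most $L$ from the zero to a given pole is $c_n\pi L^2/A$, where $c_n=(n-3)U_{n-1}/U_n$.

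**Lemma 3.** *For $n\ge5$ and $k\ge1$,*
$$V_n=\frac{\pi^{n-2}W_{n-3}}{n(n-1)}\asymp\pi^nn^{-5/2},\qquad z_k=\frac{\pi^{k-2}W_{k-1}}{k}\asymp\pi^kk^{-3/2}, \tag{2}$$
$$\sum_{j=1}^{k-1}z_jz_{k-j}\le\tfrac32z_k. \tag{3}$$

*Proof.* Since $\dim_{\mathbb C}\mathcal H_n=n-1$, we have $V_n=(n-1)!\,\mathrm{Leb}\{\operatorname{area}\le1\}$ and $\mathbb E[1/\operatorname{area}X]=1/(n-2)$. The first identity gives $V_n$.

A saddle connection from the zero to a pole lifts to two oriented invariant saddle connections of twice the length, on a surface of twice the area. So on surfaces $X$ of area $A$, the holonomies of oriented invariant saddle connections have mean density $nc_n/A$. By the definition of the fibre measure,
$$z_{n-1}=V_n\,\frac{nc_n}{n-2}.$$
This gives (2) for $k\ge4$.

The case $k=1$ is our convention. A piece with $k=2$ is a triangle on $e$ whose apex is defined modulo $v$, so $z_2=\int_0^\infty|v|e^{-|v|h}dh=1$. Almost every piece with $k=3$ is a torus with a segment $v$ drawn on it. Thus $z_3$ is the integral of $e^{-\det}$ over $\mathrm{GL}_2^+(\mathbb R)/\mathrm{SL}_2(\mathbb Z)$ for Lebesgue measure, which is $\zeta(2)$. These values agree with (2).

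For (3), let $Z=\sum z_kx^k$ and substitute $x=\sin(\pi s)/\pi$. For any series $f=\sum f_kx^k$, the coefficient of $x^k$ in $\partial_s^2f$ is
$$(k+1)(k+2)f_{k+2}-\pi^2k^2f_k .$$
By (2), $\partial_s^2Z=2$. Hence $Z=s+s^2$ and $\partial_s^2(Z^2)=2+12Z$. The ratios $r_k=z_k^{-1}\sum_jz_jz_{k-j}$ therefore satisfy
$$r_1=0,\qquad r_2=1,\qquad r_{k+2}=r_k+\frac{12}{\pi^2k^2}.$$
Along both parities they increase to $3/2$. ∎

### 3.4 Pieces containing an empty rectangle

Call $(Y,e)\in\mathcal B_k(v)$ *$H$-empty* if no trajectory leaving the interior of $e$ orthogonally to the right meets $\Sigma$ before time $H/|v|$.

**Lemma 4.** *For $k\ge2$ and $H>0$, the $H$-empty pieces have weight at most $\frac32z_ke^{-H}$.*

*Proof.* Discard the null set of pieces with a saddle connection orthogonal to $e$. The orthogonal flow is then minimal, so some trajectory from the interior of $e$ hits $\Sigma$. A shortest one has length $h\ge H/|v|$. Its endpoint is the apex of an immersed triangle $T$ with base $e$, which meets $\Sigma$ only at its vertices.

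We claim that $T$ is admissible. Suppose two such immersed triangles $T,T'$ overlap. Develop them in the plane from a common interior point. The two immersions agree on the convex set $T\cap T'$, so a vertex of either triangle that lies in the other is a vertex of both. Use barycentric coordinates with $T=\{x_i\ge0\}$.

*Suppose $T'$ is a nontrivial translate of $T$.* Then $T'=\{x_i\ge b_i\}$ with $\sum b_i=0$. After exchanging the triangles and renumbering, we may assume $b_1,b_2\ge0$. Overlap gives $0<b_1+b_2<1$. The vertex $(b_1,b_2,1-b_1-b_2)$ of $T'$ then lies in $T$ without being a vertex of $T$, which is impossible. So the interior of $T$ is embedded, and in particular it does not meet $e$.

*Suppose $T'=\iota T$.* Then $T'=\{x_i\le b_i\}$ with $\sum b_i=2$, and overlap forces all $b_i>0$. If $b_1\ge1$, then $(1,0,0)$ lies in $T'$ without being a vertex of $T'$. By symmetry, all $b_i<1$. Then every side of $T'$ meets the interior of $T$. One of these sides is $\iota e=e$, a contradiction.

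Thus the sides of $T$ and $\iota T$ extend to an invariant triangulation, which proves the claim.

Now apply the bijection of Lemma 2 to $T$, keeping the vector of $e$ fixed. The weight in question is at most
$$\sum_jz_jz_{k-j}\int_{H/|v|}^\infty|v|e^{-|v|h}\,dh\le\tfrac32z_ke^{-H}.\qquad∎$$

## 4. The Delaunay tree and its flips

We use the standard properties of the Delaunay decomposition of $(X,\Sigma)$ [MS]. Each cell is a convex polygon inscribed in an immersed disc whose interior misses $\Sigma$. The decomposition is preserved by $\iota$, and is unaffected by rotating or rescaling $X$. On nearby surfaces, the Delaunay decomposition refines that of $X$.

When the decomposition is a triangulation, it gives a presentation $X=X(P)$. Let $\tau(X)$ be the dual trivalent tree, taken without a planar structure. Its *nodes* are the triangles of $P$, and its leaves are the $n$ leaves of $X$. The sizes of a triangle are the numbers of leaves in the three branches at that node.

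Two adjacent nodes have four branches attached to them, grouped in two pairs. A *flip* changes this pairing and leaves the rest of the tree unchanged.

**Lemma 5.** *For almost every $X$, the tree $\tau(a_tX)$ is defined for all but finitely many $t\in[0,4]$, including at both endpoints. At each exceptional time it is unchanged or undergoes one flip. A flip occurs at a pair $\Pi,\iota\Pi$ of admissible quadrilateral Delaunay cells, whose sizes are those of the four branches.*

*Proof.* Refine the Delaunay decomposition to an invariant triangulation, giving $X=X(P)$. The two angles opposite an added edge sum to $\pi$. For an inner edge of $P$, this is a linear equation in two angles of $P$. For a side of $P$, it says that one angle equals $\pi/2$.

The shapes of the triangles of $P$ vary independently. The equations for two different edges of $P$ involve disjoint sets of angles, with at most two angles from any one triangle. So they are independent. The surfaces needing at least two added $\iota$-orbits of edges therefore lie in countably many submanifolds of codimension two. Almost every $a_t$-orbit avoids them.

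For $t\in[0,4]$, the Delaunay edges of $a_tX$ have bounded length on $X$. So only finitely many quadrilaterals occur as cells. For each of them, being cyclic is an analytic condition on $t$, which almost surely fails at $t=0$ and $t=4$. This gives finiteness.

At an exceptional time, exactly one orbit of edges is missing. If it is an invariant edge, the cell is a rectangle centred at a leaf, and both diagonals give the same tree. Otherwise the non-triangular cells are two admissible quadrilaterals $\Pi,\iota\Pi$, and changing their diagonals is a flip. ∎

Consider a polygon inscribed in a circle of radius $R$, whose sides subtend arcs $2\alpha_1,\dots,2\alpha_r$. Then $\sum\alpha_i=\pi$, and twice its area is $R^2\sum\sin2\alpha_i$. Put
$$S=\sum_i|\sin2\alpha_i| .$$

**Lemma 6.** *Fix such a polygon $\Pi$ and sizes $k_i$. The weight of the tuples of pieces for which $\Pi$ is a Delaunay cell, multiplied by $e^{-2\operatorname{area}\Pi}$, is at most $\frac32e^{-R^2S}\prod z_{k_i}$.*

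*Proof.* If all $\alpha_i\le\pi/2$, then $2\operatorname{area}\Pi=R^2S$ and the bound is immediate.

Otherwise exactly one $\alpha_i$ exceeds $\pi/2$. If $\Pi$ is Delaunay, then $k_i\ge2$. For if $k_i=1$, then $\iota\Pi$ is adjacent to $\Pi$ along $e_i$ and has a vertex inside the circumscribed disc.

The rectangle inscribed in the circle with side $e_i$ lies to the right of $e_i$ and has area $H=2R^2|\sin2\alpha_i|$. Its interior misses $\Sigma$.

Orthogonal trajectories from $e_i$ agree in $X$ and in $Y_i$ until they reach $\iota e_i$. Suppose this first happens inside the rectangle. The swept segment is parallel to $\iota e_i$, has the same length, and has no point of $\Sigma$ in its interior, so it coincides with $\iota e_i$. Then $Y_i$ has a cylinder orthogonal to $e_i$, which is a null condition.

So $Y_i$ is almost surely $H$-empty. Apply Lemma 4 and note that $2\operatorname{area}\Pi+H=R^2S$. ∎

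For a quadrilateral, write
$$\omega=\prod_{i=1}^4\sin\alpha_i,\quad p_1=\sin(\alpha_1+\alpha_2),\quad p_2=\sin(\alpha_2+\alpha_3),\quad p_3=\sin(\alpha_1+\alpha_3).$$

**Lemma 7.** *Integrating over the simplex $\alpha_i>0$, $\sum\alpha_i=\pi$, we have*
$$\int\frac{\omega p_1p_2}{S^3}\,d\alpha_1d\alpha_2d\alpha_3\le\frac{7\zeta(3)}{192}.$$

*Proof.* We have $4p_1p_2p_3=\sum\sin2\alpha_i\le S$. Ptolemy's theorem gives
$$p_1p_2=\sin\alpha_1\sin\alpha_3+\sin\alpha_2\sin\alpha_4\ge2\sqrt\omega .$$
Permuting the $\alpha_i$ gives the same bound for $p_1p_3$ and $p_2p_3$. With $p=\max p_i$, it follows that
$$4p_1p_2p_3\ge8p\sqrt\omega,\qquad p\ge2\sqrt\omega .$$

We claim that $\omega\le S^2/48$. The claim is symmetric, so assume $\alpha_1\ge\dots\ge\alpha_4$.

If $\alpha_1\le\pi/2$, then $\pi/3\le\alpha_2+\alpha_3\le2\pi/3$. Hence $p\ge\sqrt3/2$ and $S\ge4\sqrt{3\omega}$.

If $\alpha_1=\pi-\beta$ with $\beta<\pi/2$, then $\sin(2\beta/3)\le p\le\sin\beta$. Hence
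$$S=4p_1p_2p_3+4\sin\beta\cos\beta\ge8\sqrt\omega\,\big(\sin\tfrac{2\beta}3+\cos\beta\big)\ge4\sqrt{3\omega}.$$
The last step uses concavity on $[0,\pi/2]$. This proves the claim.

The integrand is therefore at most $1/(192p_3)$. Finally,
$$\int\frac{d\alpha}{p_3}=\int_0^\pi\frac{\beta(\pi-\beta)}{\sin\beta}\,d\beta=7\zeta(3),$$
by the expansion $\beta(\pi-\beta)=\frac8\pi\sum_{j\text{ odd}}j^{-3}\sin j\beta$. ∎

**Proposition 8.**

(a) *The expected number of nodes of $\tau(X)$ with sizes $k_1,k_2,k_3$ is $\ll n^{5/2}(k_1k_2k_3)^{-3/2}$.*

(b) *Consider the pairs $(t,\Pi)$ where $t\in[0,4]$ and $\Pi$ is a rooted admissible Delaunay cell of $a_tX$ with sizes $(k_1,\dots,k_4)$. Their expected number is at most*
$$112\,\zeta(3)\,\frac{z_{k_1}z_{k_2}z_{k_3}z_{k_4}}{V_n}\ll n^{5/2}(k_1k_2k_3k_4)^{-3/2}.$$

Each flip accounts for eight rooted cells in total: two quadrilaterals, with four roots each.

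*Proof.* Put $u_j=(\cos\theta_j,\sin\theta_j)$, with $\theta_{j+1}=\theta_j+2\alpha_j$.

(a) Write the vertices of a triangle as $c+Ru_j$. Modulo translation, the classical Blaschke–Petkantschin formula gives
$$d\Pi=R^3\Big(\sum\sin2\alpha_j\Big)\,dR\,d\theta_1d\theta_2d\theta_3 .$$
Apply Lemmas 2 and 6 and integrate over $R$ and $\theta_1$. The expectation is
$$\ll V_n^{-1}\prod z_{k_i}\int S^{-1}\,d\alpha_1d\alpha_2 .$$
The integral is finite because $S\ge2|\sin2\alpha_1\sin2\alpha_2|^{1/2}$. Now use (2).

(b) Apply Lemma 2 on $X$ to the quadrilateral $\Pi_0=a_{-t}\Pi$. Its vertices are $a_{-t}(c+Ru_j)$.

To compute the Jacobian, differentiate the vertices and apply $a_t$, which preserves area. The variable $\theta_j$ contributes only a tangential component $R\,d\theta_j$ at the $j$-th vertex. After absorbing a common translation into $dc$, the normal component at that vertex is
$$\langle u_j,dc\rangle+dR-\tfrac R2\cos2\theta_j\,dt .$$
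So the map $(t,R,\theta_1,\dots,\theta_4)\mapsto\Pi_0$ has Jacobian
$$\tfrac12R^5\,\big|\det(1,\cos\theta_j,\sin\theta_j,\cos2\theta_j)_{j\le4}\big|=16R^5\,\omega p_1p_2\,\Big|\sin\tfrac12\sum\theta_j\Big| .$$
The equality follows from Vandermonde's identity in the variables $e^{i\theta_j}$, since $\prod_{i<j}\sin\frac{\theta_j-\theta_i}2=\omega p_1p_2$.

Because $a_t$ preserves weights, Lemma 6 applies at time $t$. The integrations contribute the following factors:

* the time $t$ gives $4$;
* the angle $\theta_1$, at fixed $\alpha$, gives $\int_0^{2\pi}|\sin(2\theta_1+\mathrm{const})|\,d\theta_1=4$;
* the change of variables $d\theta_2d\theta_3d\theta_4=8\,d\alpha$ gives $8$;
* the radius gives $\int_0^\infty R^5e^{-R^2S}dR=S^{-3}$.

By the area formula and Lemma 7, the expectation is at most
$$\frac32\cdot16\cdot4\cdot4\cdot8\cdot\frac{7\zeta(3)}{192}\cdot\frac{\prod z_{k_i}}{V_n}=112\,\zeta(3)\,\frac{\prod z_{k_i}}{V_n}.\qquad∎$$

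## 5. Proof of Theorem A

Let $n\in\{2g+1,2g+2\}$ correspond to $\mathcal M$. By taking $C$ large, we may assume that $n$ is large. The *type* of a node is its sorted triple of sizes $k_1\le k_2\le k_3$. Every trivalent tree with $n$ leaves has a node with $k_3\le n/2$, and at most one node with $k_3<n/2$.

**Step 1: a balanced central node.** Consider the types with $k_3\le n/2$ and $k_1=j$. There are at most $j+1$ of them, and they satisfy $k_2,k_3\ge n/4$. By Proposition 8(a), the probability of having such a node with $j<\delta n$ is
$$\ll n^{-1/2}\sum_{j<\delta n}j^{-1/2}\ll\delta^{1/2}.$$
Fix an absolute $\delta>0$ for which this probability is at most $1/4$.

Each type with $k_1\ge\delta n$ occurs with probability $\ll n^{-2}$. Those among them with $k_3=n/2$ contribute $O(1/n)$ in total. So with probability at least $1/2$, the tree has a node, necessarily unique, with type in
$$D=\{k:\ \delta n\le k_1\le k_2\le k_3<n/2,\ \ k_1+k_2+k_3=n\}.$$

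**Step 2: many disjoint events.** Let $1\le\ell\le n/2$ be an integer. Partition $D$ according to the value of $(\lfloor k_1/\ell\rfloor,\lfloor k_2/\ell\rfloor)$. There are at most $n^2/\ell^2$ classes.

For a class $I$, let $A_I$ be the event that some node has type in $I$. These events are disjoint and $\mathrm{SO}(2)$-invariant, and $\mu(A_I)\ll\ell^2/n^2$.

Call $I$ *heavy* if $\mu(A_I)\ge\ell^2/(4n^2)$. The other classes have total mass at most $1/4$, so the heavy classes have total mass at least $1/4$. Hence there are at least $c_0n^2/\ell^2$ heavy classes, for an absolute constant $0<c_0\le1/4$.

**Step 3: the events are almost invariant.** For almost every $X\in A_I\setminus a_4^{-1}A_I$, some flip during $[0,4]$ destroys a node of type $k\in I$ and creates no node with type in $I$.

The four sizes of this flip are $x,\,y,\,w-j,\,j$, where $(x,y,w)$ is an ordering of $k$ and $1\le j\le w/2$. The first three are at least $\delta n/2$. By Proposition 8(b), the expected number of such flips with given $k$ and $j$ is $\ll n^{-2}j^{-3/2}$.

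After the flip, some node has sizes $(x+j,\,y,\,w-j)$ or $(x,\,y+j,\,w-j)$. Its type differs from $k$ by at most $j$ in each coordinate, and is not in $I$.

Among all types, $I$ is defined by six inequalities, each involving a single coordinate. So some coordinate of $k$ lies within $j$ of one of six thresholds. Fixing one coordinate leaves at most $\ell$ elements of $I$, and $|I|\le\ell^2$. Hence there are $O(\ell\min(j,\ell))$ possibilities for $k$. Summing over $j$ gives
$$\mu(A_I\setminus a_4^{-1}A_I)\ll n^{-2}\sum_{j\ge1}j^{-3/2}\,\ell\min(j,\ell)\ll\frac{\ell^{3/2}}{n^2}.$$
For a heavy class, this is $\ll\ell^{-1/2}\mu(A_I)$.

**Step 4: conclusion.** Let $f=\sum b_I1_{A_I}$, summed over heavy classes. At each point, at most two of the functions $1_{A_I}\circ a_4-1_{A_I}$ are nonzero. Therefore
$$\mathcal E(f)\le2\sum_Ib_I^2\,\mu(A_I\setminus a_4^{-1}A_I)\ll\ell^{-1/2}\|f\|^2 .$$

Take $\ell=\lfloor n\sqrt{c_0/(m+1)}\rfloor$. If $C$ is large, the hypothesis $Cm^{1/4}g^{-1/2}<1/4$ ensures that $\ell\ge1$. There are then at least $m+1$ heavy classes, and $\ell^{-1/2}\ll m^{1/4}g^{-1/2}$. Lemma 1 completes the proof. ∎

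## 6. Proof of Theorem B

Let $\mathcal M'$ be the cover of $\mathcal M$ on which the $n$ leaves are labelled. It is the connected stratum $\mathcal Q(n-4,-1^n)$ with labelled poles.

For $g\ge2$, permutations of the Weierstrass points act faithfully on $H_1(X;\mathbb Z/2)$. So for even $q$, each component of $\mathcal M(q)$ covers $\mathcal M'$. It therefore suffices to find the eigenvalue on $\mathcal M'$.

The tree $\tau(X)$ separates the leaves labelled $1,2,3,4$ into two pairs, in one of three ways. The deck group permutes the three ways transitively. So the event $A$ that the pairing is $12|34$ has probability $1/3$. By the same symmetry, $\mathcal E(1_A)=\rho/3$, where $\rho$ is the probability that $X$ and $a_4X$ have different pairings.

The pairing changes only at a flip whose four branches each contain one of the four chosen leaves. Given the unlabelled surface, the labels are uniformly distributed. So Proposition 8(b) and (2) give
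$$\rho\le\frac{112\,\zeta(3)}8\sum_{k_1+\dots+k_4=n}\frac{\prod z_{k_i}}{V_n}\cdot\frac{24\,k_1k_2k_3k_4}{n(n-1)(n-2)(n-3)},$$
that is,
$$\rho\le\frac{336\,\zeta(3)}{\pi^6(n-2)(n-3)W_{n-3}}\sum_{j_1+\dots+j_4=n-4}\ \prod_iW_{j_i}.$$

The series of $-\log\cos u$ in $u^2$ has nonnegative coefficients. Hence $\cos(\sqrt2u)\le\cos^2u$ for $0\le u\le\pi/(2\sqrt2)$, and so
$$W_j\le\sqrt2\,W_{2j}=\sqrt2\,\pi\binom{2j}j4^{-j}.$$
The numbers $\binom{2j}j4^{-j}$ have generating function $(1-x)^{-1/2}$. The sum over the $j_i$ is therefore at most $4\pi^4(n-3)$. Also $W_{n-3}^2\ge W_{n-3}W_{n-2}=2\pi/(n-2)$. Thus
$$\rho\le\frac{1344\,\zeta(3)}{\pi^2\sqrt{2\pi(n-2)}}<\frac{65.32}{\sqrt{n-2}}.$$

The variance of $1_A$ is $2/9$. Hence $\mathcal E(f)\le\frac32\rho\|f\|^2$ on the span of $1$ and $1_A$. For $g\ge20000$,
$$\frac34\rho<\frac{49}{\sqrt{2g-1}}\le\frac{35}{\sqrt g}<\frac14 .$$
Apply Lemma 1 with $\varepsilon=35/\sqrt g$. ∎

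## 7. Mixing and Teichmüller curves

Let $g$ be large and put $\varepsilon=Cg^{-1/2}$. By Theorem A, there is a real eigenfunction $f$ on $\mathcal M$ with eigenvalue $\lambda\in(0,\varepsilon]$. It has mean zero. In (1), take $u\ge0$, so that $0<1/2-u\le2\lambda$. Then
$$\langle f\circ a_t,f\rangle\ge e^{-2\varepsilon t}\|f\|^2\qquad(t\ge0).$$
So the exponential rate of mixing of the Teichmüller flow on $\mathrm{SO}(2)$-invariant functions is $O(g^{-1/2})$.

*Proof of Corollary C.* The last inequality gives $\mathcal E(f)\le8\varepsilon\operatorname{Var}(f)$. By approximation, some continuous, compactly supported, $\mathrm{SO}(2)$-invariant function $h$ satisfies
$$\mathcal E(h)<10\,\varepsilon\operatorname{Var}(h). \tag{4}$$

We use the following result of Eskin, Mirzakhani and Mohammadi [EMM, Theorem 2.3 and Lemma 3.4]. Given $\psi\in C_c(\mathcal M)$ and $\eta>0$, there are finitely many proper affine invariant submanifolds of $\mathcal M$ such that every affine measure $\nu$ on $\mathcal M$ not supported in one of them satisfies $|\nu(\psi)-\mu(\psi)|<\eta$.

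Apply this to $h$, $h^2$ and $(h\circ a_4-h)^2$. It shows that (4) holds on every closed orbit outside a finite union of proper affine invariant submanifolds. Lemma 1, applied to the span of $1$ and $h$, gives $\lambda_1\le5\varepsilon$ on each such orbit.

For large $g$ we have $5\varepsilon<3/16$, whereas congruence subgroups satisfy $\lambda_1\ge3/16$ [Se]. ∎
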